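\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title[Constant principal curvatures in complex projective spaces]{Real hypersurfaces with constant principal curvatures in complex projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the real hypersurfaces with constant principal curvatures in $\C P^n$ for all sufficiently large $n$. They are exactly the open parts of the homogeneous hypersurfaces. Nothing is assumed about the number of principal curvatures, the Hopf vector field, or completeness.
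\end{abstract}

\maketitle

\section{Introduction}

A hypersurface of a Riemannian manifold is homogeneous if it is an orbit of a closed group of isometries. Such hypersurfaces come from actions of cohomogeneity one, the most basic polar actions, and their principal curvatures are constant. It is a classical problem to decide when this local property characterizes them. It does so in real hyperbolic spaces \cite{Ca38}, but not in spheres \cite{FKM81}. For the complex hyperbolic plane, whose polar actions were determined by Berndt and D\'{\i}az-Ramos in \cite{BD13}, the same authors gave a positive answer in \cite{BD07}.

For complex projective spaces the problem goes back to Takagi, who classified the homogeneous real hypersurfaces \cite{Ta73}. Let $M\subset\C P^n$ be a real hypersurface with unit normal $\xi$ and with $g$ distinct constant principal curvatures. Denote by $h$ the number of principal curvature spaces onto which $J\xi$ projects nontrivially. It is known that $M$ is an open part of a homogeneous hypersurface if $g\le 3$ (\cite{Ta75}, and \cite{Wa83} for $n=2$) or if $h=1$ \cite{Ki86}, and that $h=2$ is impossible \cite{DD11}. See \cite{Be89}, \cite{BD06} and \cite{DD11} for the analogous results in $\C H^n$, and \cite{CR15}, \cite{NR97} for surveys. All these results restrict $g$ or $h$. The main obstacle is that the preimage of $M$ under the Hopf map is not known in advance to have constant principal curvatures, so that the theory of isoparametric hypersurfaces does not apply. In this paper we remove both restrictions in all but finitely many dimensions.

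\begin{maintheorem}
There is an integer $n_0$ with the following property. A connected real hypersurface in $\C P^n$, $n\ge n_0$, has constant principal curvatures if and only if it is an open part of a homogeneous hypersurface, that is, of a tube around one of the following submanifolds:
\begin{enumerate}[{\rm(i)}]
\item a totally geodesic $\C P^k$, $0\le k\le n-1$;
\item the complex quadric $Q^{n-1}$;
\item the Segre embedding of $\C P^1\times\C P^k$, where $n=2k+1$.
\end{enumerate}
In particular, $h=1$ and $g\in\{2,3,5\}$.
\end{maintheorem}

The list is Takagi's list for $n>15$. We have not computed $n_0$, and the dimensions $3\le n<n_0$ are not settled here.

Section 2 collects the background and shows that the hypersurface may be assumed complete. Section 3 contains the proof. If an extreme principal curvature is nonzero and its principal curvature space is orthogonal to $J\xi$, an exact computation along circles gives homogeneity. In the remaining case a maximum principle yields a one-sided version of Cartan's identity \cite{Ca38}. It forces both extreme principal curvatures to be simple and very large, so that their lines of curvature are almost circles. These need not close up, but the error is small enough to obtain a decomposition of $S^{2n+1}$ that is homotopically a union of two $2$-disc bundles. This is impossible for large $n$. The use of curvature circles and of such a decomposition is modelled on M\"unzner's work \cite{Mu}, and the final obstruction is due to Grove and Halperin \cite{GH87}.

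\section{Preliminaries}

The general facts used here can be found in \cite{CR15} and \cite{NR97}. We give $\C P^n$, $n\ge2$, holomorphic sectional curvature $4$, and put $N=2n-1$. Let $M$ be a connected real hypersurface with unit normal $\xi$, shape operator $A$ and constant principal curvatures $\lambda_1\ge\dots\ge\lambda_N$. Write $\lambda_j=\cot\theta_j$ with $0<\theta_j<\pi$. Let $U=-J\xi$, and let $\phi$ be the tangential part of $J$. Then
\begin{gather}
\nabla_YU=\phi AY,\qquad (\nabla_Y\phi)Z=\langle Z,U\rangle AY-\langle AY,Z\rangle U,\label{E:structure}\\
(\nabla_YA)Z-(\nabla_ZA)Y=\langle Y,U\rangle\phi Z-\langle Z,U\rangle\phi Y-2\langle\phi Y,Z\rangle U.\label{E:codazzi}
\end{gather}

Let $\tilde M\subset S^{2n+1}\subset\C^{n+1}$ be the preimage of $M$ under the Hopf map. We identify vectors with their horizontal lifts, and regard the position $p$ and the normal $\xi$ as maps into $\C^{n+1}$. The vertical field $V=ip$ is a unit Killing field on $\tilde M$. The shape operator $S=-d\xi$ of $\tilde M$ satisfies $SV=U$ and $SY=AY+\langle Y,U\rangle V$ for horizontal $Y$. Consequently
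\begin{equation}\label{E:schur}
\det(z-S)\,\langle(z-S)^{-1}V,V\rangle=\det(z-A).
\end{equation}
The eigenvalues $\mu_1\ge\dots\ge\mu_{N+1}$ of $S$ satisfy $\mu_j\ge\lambda_j\ge\mu_{j+1}$, and they differ by at most $1$ from the ordered eigenvalues of $A\oplus0$. Since $\langle SV,V\rangle=0$ and $|SV|=1$, we have $\mu_1>0>\mu_{N+1}$. Moreover, $\mu_1>\lambda_1$ wherever $U$ is not orthogonal to the principal curvature space of $\lambda_1$.

If $\tilde M$ has constant principal curvatures, then $M$ is isoparametric. The results of Wang \cite{Wa82} and Kimura \cite{Ki86} (see also \cite{Xi00}) therefore give

\begin{theorem}\label{T:wang}
If both $M$ and $\tilde M$ have constant principal curvatures, then $M$ is an open part of a homogeneous hypersurface.
\end{theorem}

We also need the following result from \cite[Section 1]{GH87}.

\begin{theorem}\label{T:GH}
Let $D_0\to D_+$ and $D_0\to D_-$ be maps of path connected spaces whose homotopy fibres are circles. Let $F$ be the homotopy fibre of the inclusion of $D_0$ into the double mapping cylinder. Then $F$ is nilpotent and has the rational homotopy type of $S^1\times S^1\times\Omega S^3$, $S^1\times S^3\times\Omega S^5$ or $S^3\times S^3\times\Omega S^7$. In particular, $\pi_j(F)\otimes\Q=0$ for $j>6$.
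\end{theorem}

Denote by $\mathcal M$ the set of all germs of cooriented real hypersurfaces in $\C P^n$ with the constant principal curvatures $\lambda_1,\dots,\lambda_N$.

\begin{lemma}\label{L:complete}
Each germ in $\mathcal M$ extends to a complete immersed hypersurface with the same principal curvatures. Modulo isometries, $\mathcal M$ is sequentially compact in the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Say that a tensor has order $k$ if it is a polynomial in $\phi,U,A,\nabla A,\dots,\nabla^kA$, with contractions allowed, whose coefficients depend only on $n$ and the $\lambda_j$. The tensors $\nabla\phi$ and $\nabla U$, the curvature tensor, and the projections $P$ onto the principal curvature spaces have order $0$. By \eqref{E:codazzi} and the Ricci identity, permuting the arguments of $\nabla^{k+2}A$ changes it by a tensor of order $k$. As $\tr A$ is constant, $\Delta\nabla^kA$ has order $k$. Applying $\Delta$ repeatedly to the constant $\tr A^2$, as in \cite{Si68}, we find by induction that $|\nabla^{k+1}A|^2$ has order $k$. Hence each $\nabla^kA$ is uniformly bounded on $\mathcal M$.

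Differentiating $P(\nabla A)P=0$ shows that $P(\nabla^kA)P$ has order $k-1$. Among any $N+1$ principal vectors, two belong to the same principal curvature. Therefore $\nabla^{N-1}A$ has order $N-2$. Thus, along the geodesic $t\mapsto\exp(tv)$, the position, a parallel frame and the components of $\phi,U,A,\dots,\nabla^{N-2}A$ solve a fixed analytic system of ordinary differential equations with parameter $v$. The initial values lie in a bounded set. So there is $r>0$ such that, for each germ, the position at time $1$ is an analytic immersion of the ball $|v|<r$, with differential uniformly close to an isometry. It agrees with the exponential map of the germ near $0$, so by analyticity it has the same principal curvatures everywhere. Analytic continuation now gives the first assertion, and continuous dependence on the initial values gives the second.
\end{proof}

Throughout the paper, $C$ and $c$ denote positive absolute constants, which may change from line to line. The constants implied by $O(\cdot)$ are absolute too. In particular, none of them depends on $n$. Operators carry the operator norm, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

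\section{Proof of the Main Theorem}

Homogeneous hypersurfaces have constant principal curvatures, so only the converse has to be proved.

\subsection{A principal curvature space orthogonal to $U$}

\begin{proposition}\label{P:exact}
If the principal curvature space of some $\lambda\neq0$ is everywhere orthogonal to $U$, then $M$ is an open part of a homogeneous hypersurface.
\end{proposition}

\begin{proof}
We work on the open dense subset of $\tilde M$ where $\mathcal K=\ker(\lambda-S)$ has locally constant rank. Put $\kappa=1+\lambda^2$ and $m=\lambda/\kappa$. For sections $X,Y$ of $\mathcal K$ and any $Z$, the Codazzi equation gives $\langle(\nabla_XS)Y,Z\rangle=\langle(\nabla_ZS)Y,X\rangle=0$. Hence $\mathcal K$ is autoparallel. A unit speed geodesic tangent to $\mathcal K$ satisfies $p''=\lambda\xi-p$ and $\xi'=-\lambda p'$. So, if $X$ is a local horizontal unit section of $\mathcal K$, then for small $t$ the map
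\[
F_t=p+\frac{\sin t}{\sqrt\kappa}X+\frac{1-\cos t}{\kappa}(\lambda\xi-p)
\]
takes values in $\tilde M$ and preserves $\lambda p+\xi$.

Fix a point $p_0$. The orthogonal complement $\mathcal N$ of $p$, $\xi$ and $p'$ is constant along the circle $F_t(p_0)$. It has odd dimension and is invariant under $S$. Let $L_t$ be the restriction of $\lambda-S$ to $\mathcal N$ at $F_t(p_0)$. Let $\Psi_t$ be the restriction of $dF_t$ to $\mathcal N$ followed by the projection onto $\mathcal N$. Differentiating the formula for $F_t$ and the invariance of $\lambda p+\xi$ gives
\[
\Psi_t=mL_0+\cos t\,(1-mL_0)+\sin t\;\Omega,\qquad L_t\Psi_t=L_0,
\]
for some fixed endomorphism $\Omega$.

The circle is horizontal, so $V\in\mathcal N$ along it. The vector $e=L_tV=i(\lambda p+\xi)$ is constant, with $\langle e,V\rangle=\lambda$ and $|e|^2=\kappa$. With $u(y)=1+\lambda y+\kappa y^2$ we therefore have
\[
\langle(1-yL_t)^{-1}V,V\rangle=u(y)+y^3\langle L_t(1-yL_t)^{-1}e,e\rangle.
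\]
Define $\chi(y)=\det(1-y(\lambda-A))$ and
\[
D_t(y)=\det(\Psi_t-yL_0),\qquad E_t(y)=\langle L_0\adj(\Psi_t-yL_0)e,e\rangle.
\]
Then \eqref{E:schur} becomes
\[
u(y)D_t(y)+y^3E_t(y)=D_t(0)\chi(y).
\]
Both sides are trigonometric polynomials in $t$, so this holds for all $t$. Put $y^*=2m-y$. As $\Psi_\pi-y^*L_0=-(\Psi_0-yL_0)$, we have $D_\pi(y^*)=-D_0(y)$ and $E_\pi(y^*)=E_0(y)$. Eliminating $E_0$ from the identities at $(0,y)$ and $(\pi,y^*)$ yields
\[
\bigl(u(y)y^{*3}+u(y^*)y^3\bigr)D_0(y)=y^{*3}\chi(y)+D_0(2m)\,y^3\chi(y^*).
\]
The factor on the left equals $\frac{2m}{\kappa}\bigl((\lambda^2+3)(y-m)^2+m^2(3\lambda^2+1)\bigr)$, which has a nonreal root. All roots of $\chi$ are real. Evaluating at that root, we see that $\chi$ determines $D_0(2m)$, and hence the whole polynomial $D_0(y)=\det(1-y(\lambda-S))$. Thus the eigenvalues of $S$ do not depend on $p_0$, and Theorem~\ref{T:wang} applies.
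\end{proof}

\subsection{The extreme principal curvatures}

The next inequality replaces Cartan's identity. It does not involve the gaps between the principal curvatures.

\begin{lemma}\label{L:cartan}
Assume that $\mu_1$ has a local maximum $\mu>\lambda_1$ at a point of $\tilde M$. Then, at that point, for all $\ell>0$ and $z=\mu+\ell$,
\[
\sum_{j=2}^{N+1}\frac{1+\mu\mu_j}{z-\mu_j}\le\frac{z(2+3\ell)}{\ell^2}.
\]
\end{lemma}

\begin{proof}
By interlacing, $\mu_1$ is simple, hence smooth, near the point. Let $X$ be a unit eigenvector. We have $\langle X,V\rangle\ne0$, because $\mu$ is not an eigenvalue of $A$. Let $G$ be the inverse of $\mu-S$ on $X^\perp$, with $GX=0$. Primes denote covariant derivatives along the geodesic with initial velocity $X$. Put
\[
T=S',\qquad W=V',\qquad K=(1+\mu S)(\mu-S),
\]
and let $H\le0$ be the Hessian of $\mu_1$. By the Codazzi equation, $TX=\operatorname{grad}\mu_1=0$. The second variation formula for a simple eigenvalue, and the Ricci identity with the Gauss equation, give
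\[
\langle HY,Y\rangle-2\langle GTY,TY\rangle=\langle(\nabla^2_{Y,Y}S)X,X\rangle=\langle S''Y,Y\rangle+\langle KY,Y\rangle.
\]
So $S''=H-2TGT-K$. Since $V=ip$ is a Killing field, $W\perp X$, $|W|\le1$ and
\[
V''=-(1+\mu S)(V-\langle V,X\rangle X).
\]

Put $Q=(z-S)^{-1}$, $\omega=\langle QV,V\rangle$, $y=TQV\in X^\perp$, and let $\Gamma=G-Q=\ell GQ>0$ on $X^\perp$. The operator $Q_A(z)=Q-QV\otimes QV/\omega$ equals $(z-A)^{-1}\oplus0$. Differentiating the logarithm of \eqref{E:schur} twice, with $z$ fixed, we get
\begin{equation}\label{E:logdet}
0=-\tr(HQ_A(z))+2\tr(QTGT)-\tr(QTQT)+\tr(QK)+\mathcal E(z),
\end{equation}
where
\[
\mathcal E(z)=\frac{-2\langle\Gamma y,y\rangle+4\langle y,QW\rangle+2\langle QW,W\rangle+2\langle QV,V''\rangle-\langle KQV,QV\rangle}{\omega}-\Bigl(\frac{\omega'}{\omega}\Bigr)^2.
\]
The operators $T$ and $K$ annihilate $X$, and $W,V''\perp X$. Hence the numerator and $\omega'$ stay bounded as $z\to\mu$, while $\omega\to\infty$. So $\mathcal E(z)\to0$. Subtracting \eqref{E:logdet} from its limit as $z\to\mu$ gives
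\[
\tr(\Gamma K)+\tr(\Gamma T\Gamma T)-\mathcal E(z)=\tr\bigl(H(Q_A(\mu)-Q_A(z))\bigr)\le0.
\]
Thus $\tr(\Gamma K)\le\mathcal E(z)$, and $\tr(\Gamma K)$ is $\ell$ times the sum in the statement.

The first three terms of the numerator add up to at most
\[
2\langle\Gamma^{-1}QW,QW\rangle+2\langle QW,W\rangle=2|W|^2/\ell\le 2/\ell.
\]
If $v_j$ are the components of $V$ in an orthonormal eigenbasis of $S$, the last two terms add up to
\[
-\sum_{j\ge2}v_j^2(1+\mu\mu_j)\Bigl(\frac{2}{z-\mu_j}+\frac{\mu-\mu_j}{(z-\mu_j)^2}\Bigr)
\le\frac{3\mu}{z}\sum_{\mu_j<0}v_j^2|\mu_j|\le3,
\]
because $|SV|=1$. Finally, $\omega\ge1/z$ by Jensen's inequality, as $\langle SV,V\rangle=0$. Hence $\mathcal E(z)\le z(2/\ell+3)$.
\end{proof}

From now on we assume that $n$ is large and that $M$ is not an open part of a homogeneous hypersurface. We will reach a contradiction. Put
\[
\gamma=\theta_1+(\pi-\theta_N).
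\]

\begin{proposition}\label{P:spectrum}
We have $\gamma\le C/\sqrt n$ and
\[
\sum_{j\ne1}\frac1{\sin^2(\theta_j-\theta_1)}\le\frac C{\gamma^2},\qquad
\sum_{j\ne N}\frac1{\sin^2(\theta_N-\theta_j)}\le\frac C{\gamma^2}.
\]
In particular, $\theta_2-\theta_1\ge c\gamma$ and $\theta_N-\theta_{N-1}\ge c\gamma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:complete}, $\mu_1$ attains a maximum $\mu>0$ on $\mathcal M$, and $\mu_{N+1}$ attains a minimum $-\mu'<0$. If $\lambda_1>0$, Proposition~\ref{P:exact} shows that $\mu>\lambda_1$, and this is trivial if $\lambda_1\le0$. Likewise $-\mu'<\lambda_N$. For $0<t\le1$ define $\zeta,\zeta'\in(0,\pi/2)$ by
\[
\cot\zeta=z=\mu+t(1+\mu),\qquad\cot\zeta'=\mu'+t(1+\mu'),
\]
and put $\beta=\zeta+\zeta'$. For $x=\cot a<z$ we have
\[
\frac{1+\mu x}{z-x}=\frac{1+\mu z}{1+z^2}\cot(a-\zeta)+\frac{z-\mu}{1+z^2},
\]
and $(1+z^2)/(1+\mu z)\le6$. We apply Lemma~\ref{L:cartan} to a germ where $\mu$ is attained. Using $\mu_j\ge\lambda_j$ for $j<N$ and $\mu_N,\mu_{N+1}\ge-\mu'$, we obtain
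\[
\sum_{j=2}^{N-1}\cot(\theta_j-\zeta)\le\frac C{t^2}+\frac2\beta.
\]
Reversing $\xi$ gives the same bound for the sum of the $\cot(\pi-\theta_j-\zeta')$. Adding both inequalities,
\begin{equation}\label{E:sum}
\sum_{j=2}^{N-1}\frac{\sin\beta}{\sin(\theta_j-\zeta)\sin(\theta_j+\zeta')}\le\frac C{t^2}+\frac4\beta,
\end{equation}
where all the sines are positive.

For $t=1$ we have $\beta\le\pi/2$, and \eqref{E:sum} gives $\beta\le C/\sqrt n$. Thus $\mu,\mu'\ge c\sqrt n$. It follows that $\lambda_1\ge\mu-1$ and $-\lambda_N\ge\mu'-1$, so $\gamma\le C/\sqrt n$.

Now take $t=\sqrt\gamma$. Then $\theta_1-\zeta$ and $\pi-\theta_N-\zeta'$ are $O(\gamma^{3/2})$, and \eqref{E:sum} becomes
\[
\sum_{j=2}^{N-1}\frac{\gamma^2}{\sin(\theta_j-\zeta)\sin(\theta_j+\zeta')}\le C.
\]
The two sines in each term differ by at most $\gamma$. Hence both are at least $c\gamma$, and they are comparable with each other, with $\sin(\theta_j-\theta_1)$ and with $\sin(\theta_N-\theta_j)$. Since $\sin(\theta_N-\theta_1)=\sin\gamma$, the result follows.
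\end{proof}

\subsection{Almost circular lines of curvature}

We write $\theta=\theta_1$ and $\lambda=\lambda_1$, and let $X$ be a local unit principal vector field for the simple principal curvature $\lambda$.

\begin{lemma}\label{L:gradient}
For all $Y\in TM$ we have $|\nabla_YX|\le C\theta\gamma^{-1}|(\lambda-A)Y|+C\theta|Y|$.
\end{lemma}

\begin{proof}
Let $e_1=X,e_2,\dots,e_N$ be an orthonormal basis of principal vectors. Now let $G$ be the inverse of $\lambda-A$ on $X^\perp$, with $GX=0$. With $m=\sin\theta\cos\theta$, its eigenvalues on $X^\perp$ are
\[
G_j=m+\sin^2\theta\cot(\theta_j-\theta),\qquad 0<G_j\le C\theta.
\]
Put $T=\nabla_XA$ and $\Theta Y=(\nabla_YA)X-TY$, and write $T_{jk}=\langle Te_j,e_k\rangle$, $\Theta_{jk}=\langle\Theta e_j,e_k\rangle$. By \eqref{E:codazzi}, $|\Theta|\le4$. As the principal curvatures are constant, $T_{jk}=0$ if $\lambda_j=\lambda_k$, $T_{j1}=-\Theta_{j1}$, $\nabla_YX=G(T+\Theta)Y$, and
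\[
\langle(\nabla^2_{Z,Z}A)e_j,e_j\rangle=-2\sum_{\lambda_k\ne\lambda_j}\frac{\langle(\nabla_ZA)e_j,e_k\rangle^2}{\lambda_j-\lambda_k}.
\]
For $j>1$, equations \eqref{E:structure} and \eqref{E:codazzi}, the Ricci identity and the Gauss equation give
\[
\langle(\nabla^2_{X,X}A)e_j,e_j\rangle-\langle(\nabla^2_{e_j,e_j}A)X,X\rangle=(\lambda_j-\lambda)(1+\lambda\lambda_j)+O(\lambda+|\lambda_j|).
\]
Since $\lambda+|\lambda_j|=O(1/G_j)$, we obtain
\[
\frac{1+\lambda\lambda_j+O(1)}{G_j}=2\sum_{\lambda_k\ne\lambda_j}\frac{T_{jk}^2}{\lambda_j-\lambda_k}-2\sum_{k>1}G_k(T_{jk}+\Theta_{jk})^2.
\]
We multiply by $G_j^2(G_j-m)$ and sum over $j>1$. On the left we get
\[
\sin^2\theta\sum_{j>1}\cot^2(\theta_j-\theta)+O(n\theta^2)=O(\theta^2/\gamma^2),
\]
by Proposition~\ref{P:spectrum}. On the right we symmetrize in $j,k>1$, using $G_j-G_k=G_jG_k(\lambda_j-\lambda_k)$. The terms quadratic in these $T_{jk}$ add up to $\|GTG\|_2^2$, and the remaining terms are $O(\theta^2\sqrt n\,\|GTG\|_2+\theta^4n)$. Hence $\|GTG\|_2\le C\theta/\gamma$. The claim follows from
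\[
\nabla_YX=GTG(\lambda-A)Y+\langle Y,X\rangle GTX+G\Theta Y.\qedhere
\]
\end{proof}

By Lemma~\ref{L:complete} we may replace $M$ by a complete immersed hypersurface. Let $\Sigma$ be the universal cover of $\tilde M$. The unit principal vectors for $\lambda_1$ and $\lambda_N$ define smooth maps $X_+,X_-\colon\Sigma\to\C^{n+1}$. We pass to the parallel hypersurface halfway between the two extreme focal distances, and rescale. Put $\tau=\theta-\gamma/2$, $R=2/\gamma$, and
\[
f=R(\cos\tau\,p+\sin\tau\,\xi),\qquad\nu=-\sin\tau\,p+\cos\tau\,\xi,\qquad q_\pm=f\pm\nu.
\]
The map $f$ takes values in the sphere $\Sp\subset\C^{n+1}$ of radius $R\ge c\sqrt n$. Reversing $\xi$ preserves $f$ and exchanges the two signs. In what follows, $\delta$ stands for positive quantities that depend only on $n$ and tend to $0$ as $n\to\infty$.

\begin{proposition}\label{P:tube}
The map $f$ is an immersion with unit normal $\nu$, and it induces a complete metric on $\Sigma$. For this metric, with distance $d$, the following hold.
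\begin{enumerate}[{\rm(i)}]
\item The shape operator $B$ of $f$ satisfies $|B|\le1+\delta$, $|BX_\pm\mp X_\pm|\le\delta$, and $\pm\langle Ba,a\rangle\le1-c$ for all unit vectors $a\perp X_\pm$.
\item The maps $X_\pm$ are $C$-Lipschitz.
\item There are flows $\varphi^\pm$ on $\Sigma$, with velocity $X_\pm+O(\delta)$, such that for $|t|\le4\pi$ and up to errors $O(\delta)$,
\[
q_\pm\circ\varphi^\pm_t=q_\pm,\quad
\nu\circ\varphi^\pm_t=\cos t\,\nu\mp\sin t\,X_\pm,\quad
X_\pm\circ\varphi^\pm_t=\cos t\,X_\pm\pm\sin t\,\nu.
\]
\item For each of the four maps $\varphi=\varphi^+_{\pm2\pi},\varphi^-_{\pm2\pi}$ there is a continuous map $\rho\colon\Sigma\to\Sigma$ with $d(\rho x,\varphi x)\le\delta$ and $|f(\rho x)-f(x)|\le CR^{-3}$ for all $x\in\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat $X=X_+$. Write $\mu_j=\cot a_j$. Comparing $S$ with $A\oplus0$, Proposition~\ref{P:spectrum} gives $a_1=\theta_1+O(\gamma^2)$, $a_{N+1}=\theta_N+O(\gamma^2)$, and $\theta_1+c\gamma\le a_j\le\theta_N-c\gamma$ for all other $j$. Thus $f$ is an immersion, and $B$ has the same eigenvectors as $S$, with eigenvalues $R^{-1}\cot(a_j-\tau)$. Moreover, $|(S-\lambda)X|\le1$ and $\lambda-\mu_2\ge c/\theta$. So $X$ is within $O(\theta)$ of a unit eigenvector for $\mu_1$. This proves (i).

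Put $q=\cos\theta\,p+\sin\theta\,\xi$ and $v=\sin\theta\,p-\cos\theta\,\xi$, so that
\[
f=R\cos\tfrac\gamma2\,q+R\sin\tfrac\gamma2\,v,\qquad\nu=\sin\tfrac\gamma2\,q-\cos\tfrac\gamma2\,v.
\]
Expressing $p$, $q$ and $\xi$ in terms of $f$ and $\nu$, we see from (i) that for $Y\in T\tilde M$,
\[
|Y|+\theta|(\lambda-S)Y|\le C\gamma|df(Y)|,\qquad|SY|\le C|df(Y)|.
\]
Completeness follows. Lemma~\ref{L:gradient}, the Gauss formula and $dX(V)=iX$ give
\[
|dX(Y)|\le C\theta\gamma^{-1}|(\lambda-S)Y|+C|Y|+|SY|\le C|df(Y)|,
\]
which is (ii).

Let $\varphi^+$ be the flow of the vector field $\sin\theta\,X$ of $\tilde M$, and put $b=\langle X,U\rangle$. By Lemma~\ref{L:gradient}, $|\nabla_XX|\le C\theta$. Along the flow we therefore have
\[
q'=-b\sin^2\theta\,V,\qquad v'=X+b\sin\theta\cos\theta\,V,\qquad X'=-v+O(\theta^2),\qquad b'=O(\theta^2),
\]
where $V=i(\cos\theta\,q+\sin\theta\,v)$. These equations imply (iii).

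They also imply $v''+v=O(\theta^2)$. Hence $v(2\pi)-v(0)$ and $\int_0^{2\pi}v\,dt$ are $O(\theta^2)$. With $\alpha=2\pi b(0)\sin^2\theta\cos\theta$, integration of $q'$ now gives
\[
e^{i\alpha}q(2\pi)=q(0)+O(\theta^4),\qquad e^{i\alpha}v(2\pi)=v(0)+O(\theta^2).
\]
Let $\hat x$ be the image of $\varphi^+_{2\pi}x$ under the flow of $V$ for time $\alpha$. Then $d(\hat x,\varphi^+_{2\pi}x)=O(\gamma)$, and $\Delta=f(x)-f(\hat x)$ is $O(\gamma^2)$. Since $q$ and $v$ are orthonormal, the inner products of $v(x)-v(\hat x)$ with $v(\hat x)$ and with $q(\hat x)$ are $O(\theta^4)$. So $\Delta$ differs by $O(\gamma^3)$ from its projection $\Delta^\top$ onto $T_{\hat x}\Sigma$. The map $\rho x=\exp_{\hat x}(\Delta^\top)$ satisfies (iv). The time $-2\pi$ is handled in the same way.
\end{proof}

\subsection{The monodromy}

The lines of curvature may be spirals, so that $\Sigma$ has many nearby sheets. We now show that the sheets which can be reached along paths of length comparable to $R$ all agree up to a small error. The reason is that one turn costs $R^{-3}$, whereas a loop of that length bounds a disc of area comparable to $R^2$.

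By Proposition~\ref{P:tube}(i), $|f(x)-f(x')|\ge d(x,x')/2$ whenever $d(x,x')\le1/2$. By continuity we get the following principle.
\begin{itemize}
\item[$(*)$] If two paths in $\Sigma$ start at distance less than $1/2$, and their images under $f$ stay within $r<1/4$ of each other, then the paths stay within $2r$ of each other.
\end{itemize}
In particular, $d(\varphi^\pm_tx,\varphi^\pm_tx')\le Cd(x,x')+\delta$ if $|t|\le4\pi$ and $d(x,x')\le c$.

Define $\Phi\colon\Sigma\times[-1,1]\to\C^{n+1}$ by $\Phi(x,s)=f(x)+s\nu(x)$. Its image lies within $\delta$ of $\Sp$. Let $\Pi_\pm$ be the plane spanned by $\nu$ and $X_\pm$, which we identify with the orthogonal projection onto it. For a unit vector $a\in T_x\Sigma$, $-1/2\le s\le1$ and $0\le u\le1$, we integrate $1-sB$ along a geodesic. Parts (i) and (ii) of Proposition~\ref{P:tube} give
\begin{equation}\label{E:monotone}
\langle\Phi(\exp_xua,s)-\Phi(x,s),a\rangle\ge u\bigl(c(1-\langle a,X_+(x)\rangle^2)-Cu-\delta\bigr).
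\end{equation}

A \emph{word} is a composition of at most $R^{5/2}$ of the four maps $\rho$, and the number of factors is its \emph{length}. We put $w(x,s)=(wx,s)$.

\begin{lemma}\label{L:words}
Every word $w$ preserves $f$, $\nu$, $\Pi_+$ and $\Pi_-$ up to $\delta$, and $d(wx,wx')\le2d(x,x')+\delta$ if $d(x,x')\le1/8$. Moreover, for $|t|\le\pi$ the point $w\varphi^\pm_tx$ is within $\delta$ of $\varphi^\pm_twx$ or of $\varphi^\pm_{-t}wx$.
\end{lemma}

\begin{proof}
We have $|f\circ w-f|\le CR^{-1/2}$, and the distance estimate follows from $(*)$. Let $\varepsilon\le\delta$ be a bound for $|f\circ w-f|$ and for the errors in Proposition~\ref{P:tube}. For a unit vector $a$ and $x'=\exp_x(\sqrt\varepsilon\,a)$, the chord $f(wx')-f(wx)$ equals $\sqrt\varepsilon\,a+O(\varepsilon)$, and its component along $\nu(wx)$ is $O(\varepsilon)$. Hence $\nu(wx)=\pm\nu(x)+O(\sqrt\varepsilon)$. Each factor $\rho$ changes $\nu$ by at most $\delta$, so the sign is positive by induction on the length.

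Next take $x'=\varphi^+_ux$ with $u=\varepsilon^{1/4}$. Then $q_+(wx')-q_+(wx)=O(\sqrt\varepsilon)$, and $wx'=\exp_{wx}(u'a)$ with $u'a=uX_+(x)+O(\sqrt\varepsilon)$. Inequality \eqref{E:monotone} with $s=1$ shows that $X_+(wx)$ is within $\delta$ of $X_+(x)$ or of $-X_+(x)$. The same holds for $X_-$. The last assertion now follows from Proposition~\ref{P:tube}(iii) and $(*)$.
\end{proof}

For $y=(x,s)$ and $y'=(x',s')$ we write $y\sim_ry'$ if $|s-s'|\le r$ and, for one of the two signs and some $|t|\le\pi$,
\[
d(\varphi^\pm_tx,x')\le r\quad\text{and}\quad(1\mp s)|t|\le r.
\]

\begin{lemma}\label{L:local}
The following hold for all $r$ smaller than an absolute constant.
\begin{enumerate}[{\rm(a)}]
\item If $y\sim_ry'$, then $|\Phi(y)-\Phi(y')|\le Cr+\delta$, $y'\sim_{Cr+\delta}y$, and $wy\sim_{Cr+\delta}wy'$ for every word $w$.
\item If $z\in\Sp$ and $|z-\Phi(y)|\le r$, there is $y'$ with $y\sim_{Cr+\delta}y'$ and $|z-\Phi(y')|\le(1-c)r+\delta$.
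\item If $y_0\sim_ry_1\sim_ry_2\sim_ry_3$, there is a word $w$ of length at most $2$ with $wy_0\sim_{r'}y_3$, where $r'=C|\Phi(y_0)-\Phi(y_3)|+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Proposition~\ref{P:tube}(iii), $(*)$ and Lemma~\ref{L:words}. For the other parts, note that for $|t|\le4\pi$
\begin{equation}\label{E:polar}
\Phi(\varphi^+_tx,s')=q_+(x)-(1-s')\bigl(\cos t\,\nu(x)-\sin t\,X_+(x)\bigr)+O(\delta).
\end{equation}
So $(1-s',t)$ are approximate polar coordinates on a disc parallel to $\Pi_+(x)$.

(b) By symmetry we may assume that $y=(x,s)$ with $s\ge0$. Write $e=z-\Phi(y)=e_1+e_2+O(\delta)$, where $e_1\in\Pi_+(x)$, and $e_2\in T_x\Sigma$ is orthogonal to $X_+$. Fix a small absolute constant $c'$. If $|e_1|\ge c'|e|$, we use \eqref{E:polar} to choose $y'=(\varphi^+_tx,s')$ with $\Phi(y')=\Phi(y)+e_1+O(\delta)$. Otherwise we take $y'=(\exp_x(c'e_2),s)$. Then \eqref{E:monotone} and $|\Phi(y')-\Phi(y)|\le3c'|e_2|$ show that the distance to $z$ decreases by a definite factor, up to $\delta$.

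(c) Write $y_k=(x_k,s_k)$, and assume $s_0\ge0$. A step that uses $\varphi^-$ then has $|t|\le2r$. So $x_3$ is within $Cr+\delta$ of $\varphi^+_{t_0}x_0$ for some $|t_0|\le3\pi$. We minimize the distance from $x_3$ to $\bar x=\varphi^+_tx_0$ over $|t-t_0|\le1/4$. The minimum is interior, so $x_3=\exp_{\bar x}(ua)$ with $u\le Cr+\delta$ and with a unit vector $a$ such that $\langle a,X_+(\bar x)\rangle=O(\delta)$. Now
\[
\Phi(y_3)-\Phi(y_0)=\bigl[\Phi(x_3,s_3)-\Phi(\bar x,s_3)\bigr]+\bigl[\Phi(\bar x,s_3)-\Phi(x_0,s_0)\bigr].
\]
By \eqref{E:polar}, the second bracket is orthogonal to $a$ up to $\delta$. Hence \eqref{E:monotone} gives $u\le r'$, and then the second bracket has length $O(r')$. Write $t=t'+2\pi k$ with $|t'|\le\pi$ and $|k|\le2$. By \eqref{E:polar} again, $|s_0-s_3|+(1-s_0)|t'|=O(r')$. Finally, by Proposition~\ref{P:tube}(iv), $\bar x$ is within $\delta$ of $\varphi^+_{t'}wx_0$ for a word $w$ of length $|k|$.
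\end{proof}

Let $\eta>0$ be a small absolute constant, to be fixed in the next subsection. The constants $C$ and $c$ will not depend on $\eta$, and we take $n$ so large that $\delta\le\eta^2$. We write $y\sim y'$ for $y\sim_{C\eta}y'$.

A \emph{chain} is a finite sequence in $\Sigma\times[-1,1]$ whose consecutive terms are related by $\sim_{C_1\eta}$, in one order or the other. Here $C_1\ge1$ is a fixed absolute constant. By Lemma~\ref{L:local}(b), we can choose $C_1$ and an absolute constant $c_1>0$ with the following property. Given a sequence $z_i$ in $\Sp$ with $|z_i-z_{i+1}|\le c_1\eta$, and $y_0$ with $|\Phi(y_0)-z_0|\le\eta$, there is a chain $y_i$ with $|\Phi(y_i)-z_i|\le\eta$ for all $i$. We call it a \emph{lift} of the sequence.

\begin{proposition}\label{P:monodromy}
Let $\Lambda$ be a constant depending only on $\eta$, and let $n$ be sufficiently large. If $y$ and $y'$ are the ends of a chain with at most $\Lambda R$ terms and $\Phi(y)-\Phi(y')=O(\eta)$, then $wy'\sim y$ for some word $w$.
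\end{proposition}

\begin{proof}
Consider first two chains $y_i$ and $\bar y_i$, $0\le i\le L\le R^2$, with $y_0=\bar y_0$ and $\Phi(y_i)-\Phi(\bar y_i)=O(\eta)$. We claim that $w_iy_i\sim\bar y_i$ for words $w_i$ of length at most $2i$. If this holds for $i$, then Lemma~\ref{L:local}(a) gives
\[
w_iy_{i+1}\sim w_iy_i\sim\bar y_i\sim\bar y_{i+1},
\]
and Lemma~\ref{L:local}(c) provides $w_{i+1}$. The constant in $\sim$ does not grow during the induction. Indeed, the conclusion of (c) depends only on $|\Phi(w_iy_{i+1})-\Phi(\bar y_{i+1})|$, which is at most $|\Phi(y_{i+1})-\Phi(\bar y_{i+1})|+\delta$.

We now project the image of the given chain to $\Sp$ and join consecutive points, and the two ends, by short arcs. This gives a loop whose length is at most a constant times $R$, the constant depending only on $\eta$. As $n$ is large, some point of $\Sp$ is orthogonal to all points of an $R/2$-net in the loop, and the loop can be contracted to this point along great circles. Hence it has a based null-homotopy $[0,1]^2\to\Sp$ whose Lipschitz constant is at most $R$ times a constant depending only on $\eta$.

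Subdividing the square, we get points $z^k_i\in\Sp$, $0\le i,k\le L$, where $L\le\Lambda'R$ and $\Lambda'$ depends only on $\eta$. Neighbouring points are within $c_1\eta$ of each other. Each row $z^k$ starts and ends at the base point, and the row $z^L$ is constant. After repeating some terms, the image of the given chain is $O(\eta)$-close to the row $z^0$. Let $e_0=y'$ and $e_L=y$. For $0<k<L$, let $e_k$ be the last term of a lift of $z^k$ that starts at $y$. By the claim, $u_ke_k\sim e_{k+1}$ for words $u_k$ of length at most $2L$. All points $\Phi(e_k)$ are $O(\eta)$-close to $\Phi(y)$. So the same induction, now over $k$, gives $we_0\sim e_L$ with $w$ of length at most $L(2L+2)\le R^{5/2}$.
\end{proof}

\subsection{The decomposition of the sphere}

Fix a base point in $\Sigma\times[-1,1]$ and put $\Lambda=4/(c_1\eta)$. For $k=1,2$, let $\mathcal Y_k$ be the set of ends of chains with at most $k\Lambda R$ terms that start at the base point. Lifting minimal geodesics, we see that every point of $\Sp$ is within $\eta$ of $\Phi(\mathcal Y_1)$. If $(x,s)\in\mathcal Y_1$, then $(\varphi^\pm_tx,s')\in\mathcal Y_2$ for all $|t|\le\pi$ and $|s'|\le1$.

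Let $(x,s),(x',s')\in\mathcal Y_2$ have $O(\eta)$-close images under $\Phi$. Then $s'=s+O(\eta)$, by Proposition~\ref{P:monodromy}. If $\pm s\ge-3/4$, that proposition, Lemma~\ref{L:words} and Proposition~\ref{P:tube} also give
\[
q_\pm(x')=q_\pm(x)+O(\eta),\qquad\Pi_\pm(x')=\Pi_\pm(x)+O(\eta).
\]
In particular, $\nu(x')=\nu(x)+O(\eta)$ if $|s|\le3/4$.

We cover $\Sp$ by balls of radius $\eta$, and choose for each ball a point of $\mathcal Y_1$ whose image is within $\eta$ of the centre. Averaging the values of $s$, $q_\pm$, $\Pi_\pm$ and $\nu$ at these points with a smooth partition of unity, we obtain smooth maps $\sigma$, $\hat q_\pm$, $\hat\Pi_\pm$ and $\hat\nu$ on $\Sp$. Whenever $z=\Phi(x,s)+O(\eta)$ with $(x,s)\in\mathcal Y_2$, we have, up to errors $O(\eta)$,
\begin{equation}\label{E:average}
\begin{gathered}
\sigma(z)=s,\qquad\hat\nu(z)=\nu(x)\quad\text{if }|s|\le\tfrac34,\\
\hat q_\pm(z)=q_\pm(x),\quad\hat\Pi_\pm(z)=\Pi_\pm(x)\quad\text{if }\pm s\ge-\tfrac34.
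\end{gathered}
\end{equation}
It follows that $|\sigma(z)-\sigma(z')|\le C|z-z'|+C\eta$ on $\Sp$.

Let $\psi$ be the flow of the tangential part of $\hat\nu$. For a small absolute constant $a>0$ put
\[
\bar\sigma(z)=\frac1a\int_0^a\sigma(\psi_tz)\,dt.
\]
We fix $a$, and then $\eta$ much smaller than $a$, so that $|\bar\sigma-\sigma|\le1/100$ and the errors $O(\eta)$ below are less than $a/2\le1/200$. Assume that $z$ is within $\eta$ of $\Phi(x,s)$, where $(x,s)\in\mathcal Y_1$ and $|s|\le0.7$. By \eqref{E:average}, $\psi_tz$ stays within $2\eta$ of $\Phi(x,s+t)$ for $0\le t\le a$. Therefore the derivative of $\bar\sigma$ along $\psi$ at $z$ is
\[
\frac{\sigma(\psi_az)-\sigma(z)}a=\frac{a+O(\eta)}a>0.
\]
So $\bar\sigma$ has no critical values in $[-0.6,0.6]$. Define
\[
D_\pm(b)=\{z\in\Sp:\pm\bar\sigma(z)>-b\},\qquad D_0(b)=D_+(b)\cap D_-(b).
\]
For each of these three sets, the inclusion from $b=1/4$ to $b=1/2$ is a homotopy equivalence.

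\begin{proposition}\label{P:fibres}
The homotopy fibres of the inclusions $D_0(1/4)\to D_\pm(1/4)$ are circles.
\end{proposition}

\begin{proof}
We treat the positive sign. For $z\in D_+(1/2)$ the operator $\hat\Pi_+(z)$ is close to a projection of rank two. Its eigenvalues larger than $1/2$ therefore define a plane bundle $E$. Let $\mathcal S(b)$ be the unit circle bundle of $E$ over $D_+(b)$.

Define $\iota\colon D_0(1/4)\to\mathcal S(1/4)$ by $\iota(z)=(z,v)$, where $v$ is the normalized projection of $z-\hat q_+(z)$ onto $E_z$. For $(z,v)\in\mathcal S(1/4)$, let $\pi(z,v)$ be the radial projection of $\hat q_+(z)+v$ to $\Sp$. It suffices to show that $\iota$ and $\pi$ are homotopy inverse to each other, since $\iota$ covers the inclusion. For a given $z$, choose $(x,s)\in\mathcal Y_1$ with $|z-\Phi(x,s)|\le\eta$.

If $z\in D_0(1/4)$, then $z-\hat q_+(z)=-(1-s)\nu(x)+O(\eta)$, so $\iota$ is well defined. If $(z,v)\in\mathcal S(1/4)$, then \eqref{E:polar} gives $\pi(z,v)=f(\varphi^+_tx)+O(\eta)$ for some $|t|\le\pi$. So $\pi$ takes values in $D_0(1/4)$.

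For $z\in D_0(1/4)$ we have $\pi\iota(z)=f(x)+O(\eta)$. The short arc from $z$ to $\pi\iota(z)$ stays $O(\eta)$-close to the segment from $\Phi(x,s)$ to $\Phi(x,0)$. By \eqref{E:average} it lies in $D_0(1/2)$. Thus $\pi\iota$ is homotopic to the identity.

For $(z,v)\in\mathcal S(1/4)$ we have $\iota\pi(z,v)=(\pi(z,v),v')$ with $v'=v+O(\eta)$. The short arc from $z$ to $\pi(z,v)$ stays $O(\eta)$-close to the disc formed by the points \eqref{E:polar} with $s'\ge\min\{s,0\}$. By \eqref{E:average} it lies in $D_+(1/2)$, and $E$ is $O(\eta)$-close to $\Pi_+(x)$ along it. Projecting the segment from $v$ to $v'$ to $E$ along this arc, and normalizing, gives a homotopy from the identity to $\iota\pi$ inside $\mathcal S(1/2)$. Hence $\iota\pi$ is homotopic to the identity as well.
\end{proof}

The open sets $D_\pm(1/4)$ cover $\Sp$. So $\Sp$ is homotopy equivalent to the double mapping cylinder of the two inclusions in Proposition~\ref{P:fibres}. These inclusions induce bijections on components and $\Sp$ is connected, so all three sets are connected. Let $F$ be the homotopy fibre of $D_0(1/4)\to\Sp$. The set $D_0(1/4)$ misses the points where $\bar\sigma$ is close to $1$, so this inclusion is null-homotopic. Therefore $\pi_{2n+1}(\Sp)\cong\mathbb Z$ injects into $\pi_{2n}(F)$. For $n\ge4$ this contradicts Theorem~\ref{T:GH}.

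Each requirement that $n$ be large involved only absolute constants. Hence there is an integer $n_0>15$ such that, for $n\ge n_0$, every connected real hypersurface with constant principal curvatures in $\C P^n$ is an open part of a homogeneous one. Together with Takagi's classification \cite{Ta73}, this completes the proof of the Main Theorem.

\end{document}
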